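\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vb}{\bar v}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{\textbf{Smooth periodic solutions of wave equations for all frequencies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

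\section{Introduction}

This paper concerns time-periodic solutions of\footnote{\emph{Keywords:} nonlinear wave equation, periodic solutions, small divisors, Lyapunov--Schmidt reduction. \emph{MSC:} 35L71, 35B10, 37K50.}
\be\label{eq}
\begin{cases} u_{tt}-u_{xx}+f(u)=0\\ u(t,0)=u(t,\pi)=0\end{cases}
\ee
where, with $s^*=\pm1$, the function $f$ is either the completely resonant nonlinearity
\be\label{f5}
f(u)=s^*u^3+a_5u^5+a_7u^7+\dots \qquad\text{(convergent near $0$)}
\ee
or the Klein--Gordon nonlinearity
\be\label{f1}
f(u)=mu+s^*u^3 .
\ee
We show that, unless $a_5$ (respectively $m$) lies in a set of Hausdorff dimension zero, smooth solutions exist with \emph{no arithmetic restriction on the frequency}.

For monotone superlinear $f$, Rabinowitz \cite{R} found nontrivial solutions of every period $T\in\pi\mathbb Q$; see also \cite{BCN} and the survey \cite{Br}. For irrational $T/\pi$ small divisors appear. They can be bypassed for badly approximable periods \cite{McK}, \cite{BP}, \cite{BB03}. KAM and Nash--Moser methods give Cantor sets of frequencies of positive measure, see Kuksin \cite{K}, Wayne \cite{W} and Craig--Wayne \cite{CW}. In the completely resonant case such sets were obtained by Gentile--Mastropietro--Procesi \cite{GMP}, Berti--Bolle \cite{BB06}, \cite{BB08} and Baldi--Berti \cite{BaB}.

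These constructions discard the frequencies at which a high mode resonates with the solution. On the other hand, the Galerkin computations of Ficek--Maliborski \cite{FM} for $f=\pm u^3$ suggest that solutions exist at all frequencies. We construct solutions at the resonant frequencies too.

\subsection{Main results}

We write $\la\,\cdot\,\ra$ for the average on $\T$ or $\T^2$, and $|\g|=\max(|l|,|j|)$ for $\g=(l,j)\in\Z^2$. Let $\mathcal O$ be the set of pairs of positive odd integers. The functions $e_\g=2\cos(lt)\sin(jx)$, $\g\in\mathcal O$, are orthonormal. For a suitable $\s_0>0$ we work in
$$
X_*:=\Big\{u=\sum_{\g\in\mathcal O}u_\g e_\g\ \Big|\ \|u\|_*:=\sum_{\g\in\Z^2}|\hat u(\g)|\,e^{\s_0\sqrt{|\g|}}<\infty\Big\},
$$
whose elements are $C^\infty$, of Gevrey class $2$. Let
$$
\vb(t,x)=\eta(t+x)-\eta(t-x),\qquad \ddot\eta+3\la\eta^2\ra\eta+\eta^3=0,
$$
be the solution of the $0$th order bifurcation equation used in \cite{BP}, \cite{GMP}, \cite{BB06}; see Lemma \ref{base}.

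\begin{theorem}\label{T1}
Let $f$ be as in \eqref{f5}, with $s^*,a_7,a_9,\dots$ fixed. For all $a_5$ outside a set of Hausdorff dimension zero there is $\e_1>0$ with the following property. For \textbf{every} $\om>0$ with $0<s^*(\om^2-1)<\e_1$, equation \eqref{eq} has a solution
$$
\sqrt{|\om^2-1|}\;u_\om(\om t,x),\qquad u_\om\in X_*,
$$
of minimal period $2\pi/\om$, and $\|u_\om-\vb\|_*\to0$ as $\om\to1$.
\end{theorem}

\begin{theorem}\label{T2}
Let $f$ be as in \eqref{f1}. For all $m\in\R$ outside a set of Hausdorff dimension zero the following holds. For \textbf{every} $T>0$, equation \eqref{eq} has a sequence of time-dependent $T$-periodic solutions of Gevrey class $2$ whose $L^\infty$ norms tend to infinity.
\end{theorem}

\begin{remark}
Theorem \ref{T1} replaces the Cantor set of \cite{GMP} by an interval. Theorem \ref{T2} gives the conclusion of Rabinowitz's theorem, with classical solutions, for all periods, Liouville ones included. The exceptional set does not depend on the period, but it is not explicit. In particular we do not decide the case $f=\pm u^3$. We do not claim that $u_\om$ is continuous in $\om$.
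\end{remark}

Put $\om^2=1+\e$ with $s^*\e>0$ and look for solutions $\sqrt{|\e|}\,u(\om t,x)$. Equation \eqref{eq} becomes
\be\label{main}
Du=G'(u),\qquad G'(u)=u^3+bu^\nu+\e^2g(\e,u),
\ee
where $De_\g=d_\g e_\g$ and
$$
d_\g=\frac{\om^2l^2-j^2}{\e}=l^2-\frac{j^2-l^2}{\e}.
$$
For \eqref{f5} we have $\nu=5$, $b=a_5\e$, and $g$ is analytic, odd in $u$ and independent of $a_5$. For \eqref{f1} we have $\nu=1$, $b=m/\e$, $g=0$. Both theorems follow from a statement on the $(\e,b)$-plane.

\begin{proposition}\label{P1}
There are $\e_0,b_0>0$, sets $B_i\subset\R^2$ and numbers $\rho_i,t_i\in(0,1]$, $i\geq1$, with $\operatorname{diam}B_i\le\rho_i$, $|\e|\ge t_i$ on $B_i$, and
\be\label{sum}
\sum_i\rho_i^{\tau}/t_i<\infty\qquad\forall\,\tau>0,
\ee
such that, if $0<|\e|\le\e_0$, $|b|\le b_0$ and $(\e,b)\notin\bigcup B_i$, then \eqref{main} has a real solution $u\in X_*$ with $\|u-\vb\|_*\le C|b|+o(1)$ as $\e\to0$.
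\end{proposition}

\noindent{\bf Case $f=s^*u^3+a_5u^5+\dots$} The image of $B_i$ under $(\e,b)\mapsto b/\e$ has diameter at most $C\rho_i/t_i^2$. By \eqref{sum}, the numbers that belong to infinitely many of these images form a set of dimension zero. For any other $a_5$ the line $b=a_5\e$ meets only finitely many $B_i$, hence none when $|\e|$ is small. This proves Theorem \ref{T1}.

\medskip
\noindent{\bf Case $f=mu+s^*u^3$.} If $v$ solves \eqref{eq} with mass $m/p^2$, $p\in\mathbb N$, then $p\,v(pt,px)$ solves it with mass $m$. Order the $\rho_i$ decreasingly, so that $\rho_i=O(i^{-k})$ for all $k$. By \eqref{sum} we can fix a small $t_*$ with $\sum_{t_i\le2t_*}\rho_i<t_*/2$.

The sets $\{p^2\e b:(\e,b)\in B_i\}$ with $i\ge\sqrt p$ have diameters $O(p^2\rho_i)$, and $\sum_p\sum_{i\ge\sqrt p}(p^2\rho_i)^\tau<\infty$ for all $\tau>0$. So every $m$ outside a set of dimension zero lies in only finitely many of them.

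For such an $m$ and large $p$, the arc $b=m/(p^2\e)$, $t_*\le s^*\e\le2t_*$, meets only sets $B_i$ with $i<\sqrt p$. Hence an interval of values of $\e$, of length at least $cp^{-1/2}$, avoids all the $B_i$. For large $p$ it contains a point at which $p\sqrt{1+\e}\in(2\pi/T)\mathbb N$, because these points are $O(1/p)$ apart. The rescaled solution is $T$-periodic and has size of order $p$. This proves Theorem \ref{T2}.

\medskip
The idea behind Proposition \ref{P1} is the following. At a resonance the amplitude $a$ of the resonant mode solves $\mu a+ca^3+\dots=$ (a very small number). This has a very small real root even if $\mu=0$, provided that the twist $c$ is not too small. The root may be degenerate, and then the twist of a later resonance can vanish. Failure thus requires two coincidences, and should occur only near isolated points of the plane. The difficulty is to prove this with only two parameters and with no lower bound on the right-hand side. We do so by means of a family of transversality conditions that reproduces itself at each resonance.

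The splitting into regular and singular modes comes from \cite{CW}. The use of Sturm--Liouville operators for the linearized equation is in the spirit of \cite{BB06}. Removing double resonances is familiar from localization theory, e.g.\ \cite{BG}, and the sublevel estimate \eqref{pyartli} goes back to Pyartli \cite{P}.

\section{Reduction to the singular modes}

The constants $C,c>0$, also when they occur as exponents, are independent of $\e$, $b$, of all indices, and of $\e_0$, which is chosen last. The numbers $N_n,q_n$ ($n\geq 1$) below exceed $c/\e_0$, so we freely use inequalities valid when they are large. We write $|\cdot|_2$ for the $L^2$ norm. Inverses of Hessians are measured in the $L^2$ operator norm.

\subsection{Clusters}

Let $M=3\la\vb^2\ra$ and $\Om_\g=1+|d_\g|$. We call $\g\in\mathcal O$ a \emph{kernel mode} if $l=j$. The singular and regular modes are
$$
\cS:=\{\g\in\mathcal O:\ l\ne j,\ |d_\g-M|\le M/20\},\qquad \cR:=\mathcal O\setminus\cS .
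$$
Since $d_\g$ is affine in $1/\e$, there are at most $C\Lambda^2$ possibilities for $\cS\cap\{|\g|\le\Lambda\}$ as $\e$ varies.

A \emph{cluster} is a nonempty intersection of $\cS$ with a ray from the origin. We list the clusters $\cS_1,\cS_2,\dots$ by increasing $N_n:=\min_{\cS_n}|\g|$; the list may be finite. Since $d_{k\g}=k^2d_\g$, we have $|\g|\le1.06N_n$ on $\cS_n$. Moreover $l,j=|\g|(1+O(\e))$ there. Let $\g_n$ be the primitive vector of the ray, and put
$$
q_n:=|\g_n|,\qquad K_n:=N_n/q_n,\qquad N_0=K_0=1 .
$$

\begin{lemma}\label{arith}
(i) $q_{n+1}\ge cN_nK_n/|\e|$ for $n\ge0$.

(ii) If $\g\in\mathcal O$ is not parallel to $\g_n$ and $N_n/2\le|\g|\le3N_n$, then $|d_\g|\ge cK_n/|\e|$.

(iii) Let $\g\in\cS_k$, $0\le n<k$ and $N_k\ge N_n^3$. If $m\in\Z^2$ and $0<|m|\le N_n|\e|^{-1/2}$, then $\Om_{\g+m},\Om_{2\g+m}\ge cN_k/N_n^2$.

(iv) As $\e\to0$, $\Om_\g+\Om_{\g'}+|\g-\g'|\to\infty$ uniformly over pairs $\g\ne\g'$ in $\mathcal O$ that are not both kernel modes.
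\end{lemma}

\begin{pf}
Let $\beta(\g)=\om l-j$. In the first quadrant $|d_\g|$ is comparable to $|\g||\beta(\g)|/|\e|$. Since $lj'-l'j=l'\beta(\g)-l\beta(\g')$, non-parallel integer vectors satisfy
\be\label{wedge}
1\le|\g'||\beta(\g)|+|\g||\beta(\g')| .
\ee
Put $\g_0=(1,1)$. Then $|\beta(\g_n)|$ is comparable to $|\e|/(N_nK_n)$. Applying \eqref{wedge} to $\g_n,\g_{n+1}$ gives (i). Applying it to $\g_n,\g$ gives $|\beta(\g)|\ge1/(2q_n)$, hence (ii).

For (iii), compare $m$ with a vector of $\cS_n$, or with $\g_0$ if $n=0$. By \eqref{wedge} if they are not parallel, and by linearity if they are, $|\beta(m)|\ge c|\e|/N_n^2$. This dominates $|\beta(\g)|\le C|\e|/N_k$, and (iii) follows.

For non-parallel vectors, (iv) follows from \eqref{wedge}, since the ratio of their lengths is at most $1+|\g-\g'|$. For parallel ones with primitive vector $\g''$ we have $|\g''|\le|\g-\g'|$ and $|d_\g|\ge|d_{\g''}|\ge|\e|^{-1}-|\g''|^2$.
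\end{pf}

\subsection{The regular equation}

A \emph{weight} is one of the subadditive functions $\phi(r)=\s r$, $0\le\s\le\s_0$, or $\phi(r)=\s_0\sqrt r$. For functions and for matrices we put
$$
\|u\|_\phi=\sum_\g|\hat u(\g)|e^{\phi(|\g|)},\qquad
|A|_\phi=\sup_{\g'}\sum_\g|A_{\g\g'}|e^{\phi(|\g-\g'|)} .
$$
Both norms are submultiplicative. We write $\|u\|_\s$ if $\phi(r)=\s r$, and $\|u\|=\|u\|_0$. Let $Z$ be the closed span of the singular modes, and $Z_n$ the span of $\cS_1,\dots,\cS_n$.

We enlarge the problem by a small parameter $I$ and a parameter $\kappa\in[0,1]$:
$$
G_I:=G+\frac I2\,G''+\frac{(4-\kappa)I^2}{32}\,G'''' .
$$
To second order in $I$, this is the average effect of $1/\kappa$ modes of infinitely high frequency, with equal amplitudes whose squares add up to $I$.

\begin{lemma}\label{reg}
There are $\s_0\in(0,1]$ and $\rho_0>0$ with the following property. Let $\phi$ be a weight, and let $z\in Z$, $b$, $I$ be complex with $\|z\|_\phi,|b|,|I|\le\rho_0$. Then the system
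$$
\Pi_\cR(G_I'(u)-Du)=0,\qquad \Pi_\cS u=z
$$
has a unique solution near $\vb$. It is analytic in $(z,b,I)$, real for real data, and
$$
\|u-\vb\|_\phi\le C(\|z\|_\phi+|b|+|I|)+o(1).
$$
The potential $V:=G_I''(u)$ satisfies $|\la V\ra-M|\le M/100$. The inverse $\cG$ of $\Pi_\cR(V-D)\Pi_\cR$, extended by zero on $Z$, satisfies $|\Om\cG|_\phi+|\cG\Om|_\phi\le C$.
\end{lemma}

\begin{pf}
Fix $\s_0$ with $\|\vb\|_{2\s_0}<\infty$. Let $L_0=\Pi_\cR(3\vb^2-D)\Pi_\cR$, and let $T$ be its block on the kernel modes. By Lemma \ref{base}, $T$ is invertible on $L^2$. Write $T=T_1+F$, where $F$ has finitely many nonzero entries and $T_1$ is invertible in $|\cdot|_{\s_0}$ by a Neumann series. The formula
$$
T^{-1}=T_1^{-1}-T_1^{-1}(F-FT^{-1}F)T_1^{-1}
$$
gives $|T^{-1}|_{\s_0}<\infty$.

Let $L_1$ be $T$ on the kernel modes and $M-D$ on the other regular modes. Then $\Om L_1^{-1}$ and $L_1^{-1}\Om$ are bounded in $|\cdot|_{\s_0}$. The entries of $W=L_0-L_1$ vanish on pairs of kernel modes. They are $O(e^{-2\s_0|\g-\g'|})$ for $\g\ne\g'$, and $O(e^{-2\s_0\min(l,j)})$ for $\g=\g'$. By Lemma \ref{arith}(iv), and because $\Om_\g\to\infty$ uniformly when $l\neq j$ and $\min(l,j)$ is bounded, $|\Om^{-1}W\Om^{-1}|_{\s_0}\to0$. Hence $(L_1^{-1}W)^2\to0$ and $|L_0^{-1}|_{\s_0}\le C$. Since $D=3\vb^2-L_0$ on $\cR$, the operators $\Om L_0^{-1}$ and $L_0^{-1}\Om$ are bounded too.

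The residual $\vb^3-D\vb$ has no kernel component, and $\Om_\g\to\infty$ for every fixed non-kernel mode. So $\|L_0^{-1}\Pi_\cR(\vb^3-D\vb)\|_{\s_0}\to0$. The contraction principle and a Neumann series finish the proof.
\end{pf}

Define the reduced action
$$
J(z,b,I):=\big\la G_I(u)-\tfrac12uDu\big\ra .
$$
We write $J^\kappa$ when the value of $\kappa$ matters. Its critical points in $z$ at $I=0$ solve \eqref{main}. The estimate of the residual applies also to the solution of the problem restricted to the kernel modes with parameters $(b,I)$. So, as $\e\to0$, $J(0,b,I)$ converges uniformly to the function of Lemma \ref{base}. Therefore, for small $b_0$ and $|b|\le b_0$,
\be\label{start}
|J^\kappa_{II}(0,b,0)|\ge c,\qquad |J_{Ib}(0,b,0)|\ge c .
\ee

For $e\in Z$ put $\psi=\partial_eu=e-\cG Ve$. Let $\partial$ be any first derivative in $(z,b,I)$, and let $h:=\la G''''(u)\ra$, which is close to $6$. Differentiation gives, at $I=0$,
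\be\label{form}
\begin{aligned}
\partial_e^2J&=\la e\,(V-D)\psi\ra, & J_I&=\tfrac12\la V\ra,\\
\partial\,\partial_e^2J&=\la\psi^2\partial V\ra, & \partial J^0_I&=\tfrac12\la\partial V\ra,\\
\partial_e^4J&=\la G''''\psi^4\ra-3\la G'''\psi^2\,\cG(G'''\psi^2)\ra,\quad &
J^\kappa_{II}&=\tfrac{4-\kappa}{16}h-\tfrac14\la G'''\cG G'''\ra .
\end{aligned}
\ee

\begin{lemma}\label{mom}
Under the hypotheses of Lemma \ref{reg}, consider a derivative of $J$ of total order at most $5$, taken in the directions of $k\ge1$ singular modes with time frequencies $l_1,\dots,l_k$, and possibly in $b,I$. Its modulus is at most $Ce^{-\phi(\lambda)}$, where $\lambda=\min|\pm l_1\pm\dots\pm l_k|$.
\end{lemma}

\begin{pf}
To a derivative $\partial^\alpha$ associate the set $\Sigma_\alpha$ of signed sums of its time frequencies, and the norm $\sum|\hat v(\g)|e^{\phi(\operatorname{dist}(l,\Sigma_\alpha))}$. These norms are submultiplicative with respect to addition of the sets. The operator $\cG$ and the multiplications by $G_I^{(r)}(u)$ are bounded in them. Differentiating the regular equation, we find inductively that $\partial^\alpha u$ is bounded in its norm. Now differentiate $\partial_{e_\g}J=\la e_\g G_I'(u)\ra-d_\g u_\g$.
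\end{pf}

We also need to move $\e$. Given $\Lambda\ge1$ and a complex $\vartheta$ with $|\vartheta|\le\rho_0\Lambda^{-2}$, let $\e'=\e/(1-\vartheta)$. Replace $\e$ by $\e'$ in $G$, and for $|\g|\le\Lambda$ replace $d_\g$ by
$$
d_\g(\e')=d_\g+\vartheta(l^2-d_\g).
$$
This changes $d_\g$ by at most $2\rho_0\Om_\g$. So Lemma \ref{reg} and the formulas \eqref{form} remain valid for small $\rho_0$. Call $\tilde J$ the resulting reduced action; it is analytic in $\vartheta$.

\begin{lemma}\label{move}
Let $\|z\|_\s\le\rho_0$ with $\s>0$. Then $|\tilde J-J|\le C|\vartheta|\s^{-2}$. Suppose in addition that $\e'$ is real, that $\e$ and $\e'$ have the same singular modes in $|\g|\le\Lambda$, and that $z$ is supported on these modes. Then $\tilde J$ differs from the reduced action for $\e'$ by at most $Ce^{-\s\Lambda}$.
\end{lemma}

\begin{pf}
We have $\partial_\vartheta\tilde J=-\frac12\sum_{|\g|\le\Lambda}(l^2-d_\g)u_\g^2+O(1)=O(\s^{-2})$. For the second claim, the solution of the regular equation for $\e'$, truncated at $\Lambda$, solves the modified regular equation up to $O(e^{-\s\Lambda})$.
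\end{pf}

\section{The effect of one cluster}

Let $H_n(z)$ be the block of the Hessian of $J(\cdot,b,0)$ on $\cS_n$. For a unit vector $e$ in the span of a cluster, introduce a variable $E$, which stands for the squared amplitude of $e$, and put
\begin{align*}
\cK(z,b,I,E)&:=J^\kappa+\frac E2\,\partial_e^2J^\kappa+\frac{E^2}{24}\,\partial_e^4J^\kappa,\\
\cK_\infty(z,b,I,E)&:=J^0(z,b,I+E)-\frac h{32}(\kappa I^2+E^2)-\frac E2\la eDe\ra .
\end{align*}
We show that $\cK$ is close to $\cK_\infty$. By \eqref{form} this amounts to comparing $\cK_E$ with $J_I^0$, and $\cK_{EE}$ with $J^1_{II}$.

\subsection{A single mode}

\begin{lemma}\label{single}
Let $e=e_\g$ with $\g\in\cS_k$, and let $0\le n<k$, $N_k\ge N_n^3$. For complex $z\in Z_n$ and $b$ with $\|z\|_\s,|b|\le\rho_0$, the derivatives of $\cK-\cK_\infty$ of order at most $2$ in $(I,E)$, at $I=E=0$, are $O(\epsilon)$, where
$$
\epsilon=\exp(-\s N_n|\e|^{-1/2})+N_n^2/N_k .
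$$
The same holds with $\tilde J$ and the modified $D$.
\end{lemma}

\begin{pf}
The Fourier coefficients of $V$, $\partial_IV$, $G'''$, $G''''$ with $|m|>N_n|\e|^{-1/2}$ have total size $O(\epsilon)$. By Lemma \ref{arith}(iii) and the bound on $\cG\Om$, we get $\|\psi-e_\g\|=O(\epsilon)$.

Write $e_\g^2=1+\chi$, where $\chi$ has the frequencies $(\pm2l,0)$, $(0,\pm2j)$, $(\pm2l,\pm2j)$. The function $G'''$ has mean zero, and $|d|\ge cN_k^2$ near $(2l,0)$ and $(0,2j)$. So Lemma \ref{arith}(iii) also gives $\|\cG(G'''\chi)\|=O(\epsilon)$. Finally $\la e_\g^4\ra=9/4$, and the nonzero frequencies of $e_\g^4$ have length at least $N_k$. Insert these facts in \eqref{form}.
\end{pf}

\subsection{Wide clusters}

For Liouville frequencies a cluster can contain very many strongly coupled modes. We call $\cS_n$ \emph{wide} if $q_n\le\log^{20}N_n$.

\begin{lemma}\label{gap}
For every cluster and every real $z\in Z_{n-1}$ with $\|z\|_*\le\rho_0$, the matrix $H_n(z)$ has at most one eigenvalue, counted with multiplicity, in $[-c_0/K_n,c_0/K_n]$. Here $c_0>0$ is a constant.
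\end{lemma}

\begin{pf}
We drop the index $n$ from $N,q,K$, and we neglect errors $O(e^{-c\sqrt N})$. Let $e$ be a real unit vector in the span of $\cS_n$, and $\psi=e-\cG Ve$. By the decay of $\cG$ and $V$, we have $(V-D)\psi=H_ne$, and $\psi$ is supported within distance $N/50$ of $\cS_n$. Also $|\psi|_2\le C$.

Split $\psi=\psi^\parallel+\psi^\perp$ into the parts on and off the ray. Lemma \ref{arith}(ii) gives $|\psi^\perp|_2\le C|\e|/K$. With $\g_n=(l_0,j_0)$, $\xi=l_0t+j_0x$ and $\zeta=l_0t-j_0x$,
$$
\psi^\parallel=\varphi(\xi)-\varphi(\zeta),\qquad \varphi\ \text{odd},\qquad\la\varphi^2\ra\ge\tfrac12 .
$$
The frequencies of $\varphi$ have modulus in $[0.98K,1.08K]$.

Let $\Pi_\xi$ be the projection on functions of $\xi$, and $U=\Pi_\xi V$. Then $\|U-\la V\ra\|_{C^1}\le Ce^{-c\sqrt q}$, and $\Pi_\xi(V\varphi(\zeta))$ is negligible. So, with $d:=d_{\g_n}$, which is comparable to $K^{-2}$,
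\be\label{ode}
d\,\varphi''+U\varphi=R,\qquad |R|_2\le|H_ne|_2+|\Pi_\xi V\psi^\perp|_2 .
\ee
The energy $\mathcal H=d\varphi'^2+U\varphi^2$ satisfies $\mathcal H'=U'\varphi^2+2R\varphi'$. Therefore
\be\label{osc}
\max\sqrt{\mathcal H}-\min\sqrt{\mathcal H}\le Ce^{-c\sqrt q}\max\sqrt{\mathcal H}+CK|R|_2 .
\ee
If there were two small eigenvalues, we could choose $e$ in the span of their eigenvectors with $\varphi'(0)=0$. Then $\mathcal H(0)=0$, and \eqref{osc} gives $\max\sqrt{\mathcal H}\le C(c_0+|\e|)$. For small $c_0$ this contradicts $\la\varphi^2\ra\ge\frac12$.
\end{pf}

\begin{lemma}\label{wkb}
Let $\cS_n$ be wide, let $z$ be as in Lemma \ref{gap}, and let $e$ be a unit eigenvector of $H_n(z)$ with eigenvalue of modulus at most $N_n^{-2}$. At $I=E=0$, the Hessians of $\cK$ and $\cK_\infty$ with respect to $(z,b,I,E)$, $z\in Z_{n-1}$, differ by at most $\exp(-q_n^{1/21})$.
\end{lemma}

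\begin{pf}
We keep the notation of the previous proof and put $\epsilon=e^{-c\sqrt q}+N^{-1/3}$.

\emph{Step 1: $|R|_2\le C\epsilon/K$.} By Lemma \ref{arith}(ii), up to $O(K^{-2})$ the function $\psi^\perp$ is $D^{-1}$ of the part of $V\psi^\parallel$ off the ray. Hence, up to the same error, $\Pi_\xi V\psi^\perp$ is obtained from $\varphi$ by the matrix
$$
\sum_m\frac{\hat V((k-k')\g_n-m)\,\hat V(m)}{d_{k'\g_n+m}} ,
$$
where $m$ is not parallel to $\g_n$ and $|m|\le N/100$. The terms with $k\ne k'$ or $|m|\ge q/4$ contribute $O(e^{-c\sqrt q}/K)$. In the other terms pair $m$ with $-m$. Since $d_{\g+m}+d_{\g-m}=2d_\g+2d_m=O(|m|^2/|\e|)$, they contribute $O(K^{-2})$.

\emph{Step 2: the envelope of $\varphi$.} By \eqref{osc}, $\varphi$ is bounded and $\mathcal H$ is constant up to $O(\epsilon)$. On the regular modes of the ray $|\la V\ra-dk^2|\ge M/25$, so \eqref{ode} gives $\la\varphi^2\ra=\frac12+O(\epsilon)$. From \eqref{ode} we also get
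$$
\tfrac d2(\varphi^2)''+2U\varphi^2=\mathcal H+R\varphi .
$$
Write $\varphi=\varphi_++\overline{\varphi_+}$, where $\varphi_+$ has positive frequencies. The part of $\varphi^2$ with frequencies $|k|\le K/5$ is $2|\varphi_+|^2$, and there $2\la V\ra-dk^2/2\ge M$. Consequently $2|\varphi_+|^2=\frac12+O(\epsilon)$ in $L^2$, and $\la\varphi^4\ra=6\la|\varphi_+|^4\ra=\frac38+O(\epsilon)$.

\emph{Step 3.} We have $\|\psi^\perp\|\le CK^{-1}\|\psi\|\le CK^{-1/2}=O(\epsilon)$. Thus
$$
\psi^2=1+\chi+O(\epsilon)\ \text{ in }L^2,\qquad\la(\psi^\parallel)^4\ra=\tfrac94+O(\epsilon).
$$
Here $|\chi|_2\le C$, and the frequencies of $\chi$ lie in the lattice $l_0\Z\times j_0\Z$ and have length between $1.5N$ and $2.5N$. The frequencies of $(\psi^\parallel)^4$ lie in the same lattice.

It follows that $\la\psi^2\partial V\ra=\la\partial V\ra+O(\epsilon)$ and $\la G''''\psi^4\ra=\frac94h+O(\epsilon)$. Up to $O(\epsilon)$, the frequencies $m$ of $G'''$ satisfy $0<|m|<q/4$, so $G'''\chi$ is supported off the lattice. By Lemma \ref{arith}(ii), $|\cG(G'''\chi)|_2=O(\epsilon)$. We conclude by \eqref{form}, since $\dim Z_{n-1}\le q$ and $N\ge\exp(q^{1/20})$.
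\end{pf}

\subsection{Twist numbers}

Let $z$ be a nondegenerate critical point of $J|_{Z_n}$, and let $e$ belong to a later cluster. Let $s(b,I,E)$ be the corresponding critical value of $\cK|_{Z_n}$. Its second derivatives are Schur complements of the Hessian of $\cK$. The \emph{twist numbers} of $(z,e)$ are, at $I=E=0$,
$$
s_{EE},\quad s_{Eb},\quad s_{II},\quad s_{Ib},\quad
\Delta:=s_{EE}s_{II}-s_{EI}^2,\quad\Delta_*:=s_{EE}s_{Ib}-s_{EI}s_{Eb} .
$$
The numbers $s_{II}=s^\kappa_{II}$ and $s_{Ib}$ do not depend on $e$. If $\cK$ is replaced by $\cK_\infty$, the six numbers become
\be\label{ideal}
s^1_{II},\quad s_{Ib},\quad s^\kappa_{II},\quad s_{Ib},\quad
-\frac h{16}(1+\kappa)\,s_{II}^{\kappa/(1+\kappa)},\quad-\frac h{16}\,s_{Ib} ,
\ee
because $s^\kappa_{II}=s^0_{II}-\kappa h/16$. From now on $\kappa$ ranges over $\{0,1,\frac12,\frac13,\dots\}$. This set is invariant under $\kappa\mapsto\kappa/(1+\kappa)$, which is what closes the induction.

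\section{The iteration}

Fix real $(\e,b)$, and put
$$
\delta_\alpha(N):=\exp(-\log^\alpha N),\qquad r_n:=\exp(-2\s_0\sqrt{N_n}) .
$$
Starting from $z_0=0$, we construct real critical points $z_n$ of $J(\cdot,b,0)|_{Z_n}$.

Given $z_{k-1}$, let $\mu_k$ be an eigenvalue of least modulus of $H_k(z_{k-1})$, and $e_k$ a unit eigenvector. We call $k$ \emph{resonant} if $|\mu_k|<\delta_5(N_k)$. Define
$$
P_0:=\log\frac1{|\e|},\qquad
P_k:=\begin{cases}1/\delta_3(N_k)&k\text{ resonant},\\ 1/\delta_6(N_k)&\text{otherwise.}\end{cases}
$$
Let $\bar k$ be the largest $n<k$ such that $n=0$, or $n$ is resonant, or $N_n\le\log^{20}N_k$. If $\cS_k$ is wide, then $\bar k=k-1$. Step $k$ is performed if the following conditions hold; otherwise the construction stops.

\begin{itemize}
\item[(H1)] $\max(|\mu_i|,|\mu_k|)\ge\delta_{5/4}(N_k)$ for all $1\le i<k$ with $\log N_k\le\log^4N_i$.
\item[(H2)] If $\cS_k$ is wide, the Hessian of $J|_{Z_{k-1}}$ at $z_{k-1}$ has an inverse of norm at most $1/\delta_8(q_k)$, and $|s^\kappa_{II}|,|s_{Ib}|\ge\delta_{10}(q_k)$ there, for all $\kappa$.
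\item[(H3)] If $k$ is resonant and $\cS_k$ is not wide, the Hessian of $J|_{Z_{\bar k}}$ at $z_{\bar k}$ has an inverse of norm at most $1/\delta_2(N_k)$, and all twist numbers of $(z_{\bar k},e_k)$ have modulus at least $\delta_3(N_k)$, for all $\kappa$.
\end{itemize}

Suppose that (H1) holds and $|\mu_k|<\delta_{5/4}(N_k)$. Every $i$ in the range of (H1) then has $|\mu_i|\ge\delta_{5/4}(N_k)\ge\delta_5(N_i)$, so it is not resonant. Outside that range $\delta_5(N_i)\ge\delta_{5/4}(N_k)$. Hence
\be\label{far}
|\mu_i|\ge\delta_{5/4}(N_k)\ \text{ for all nonresonant }i<k,\qquad P_{\bar k}=N_k^{o(1)} .
\ee
If $\cS_k$ is not wide and $|\mu_k|\le N_k^{-2}$, Lemmas \ref{mom} and \ref{gap} show that, for some $\g\in\cS_k$,
\be\label{diag}
e_k=\pm e_\g+O(e^{-c\sqrt{q_k}}),\qquad \mu_k=\partial^2_{e_\g}J+O(e^{-c\sqrt{q_k}}),
\ee
and these errors are smaller than $\delta_9(N_k)$.

We shall use the following standard estimate. If $|\Phi'''|\ge\lambda$ on an interval, then
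\be\label{pyartli}
\{|\Phi|\le\delta\}\ \text{ is a union of at most three intervals of length }\le C(\delta/\lambda)^{1/3}.
\ee

Let $j\le n$ be the last resonant index, if there is one. Put $a=\la z\,e_j\ra$, $a_n=\la z_ne_j\ra$ and $Y_n=Z_n\ominus e_j$. If there is none, put $Y_n=Z_n$ and omit $a$.

\begin{proposition}\label{P2}
As long as (H1)--(H3) hold, the points $z_n$ can be chosen with the following properties.
\begin{itemize}
\item[(a)] $\|z_n-z_{n-1}\|\le r_nP_n^C$.
\item[(b)] The Hessian of $J|_{Y_n}$ at $z_n$ has an inverse of norm at most $P_n$.
\end{itemize}
By (b) we can eliminate $Y_n$, and obtain from $J|_{Z_n}$ an analytic function $S(a,b,I)$ on the polydisc of radius $P_n^{-C}$ about $(a_n,b,0)$.
\begin{itemize}
\item[(c)] If $j$ and $\cS_{n+1}$ exist, then $S_a(\cdot,b,0)$ takes the values $r_{n+1}^4$ and $-r_{n+1}^4$ within distance $r_{n+1}$ of $a_n$.
\item[(d)] If $j$ exists, let $\Psi(a,b)$ be any of the functions
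\be\label{list}
S_{aa},\qquad S_I,\qquad S_{aa}S^\kappa_{II}-S_{aI}^2,\qquad S_{aa}S_{Ib}-S_{aI}S_{ab}\qquad(I=0),
\ee
and let $X_\Psi=\partial_a-(\Psi_a/\Psi_b)\partial_b$. Then at $(a_n,b)$
$$
|S_{aaaa}|,\ \ |\Psi_b|,\ \ |X_\Psi^3S_a|\ \ge\ P_j^{-C}.
$$
If $j$ does not exist, then $|S^\kappa_{II}|,|S_{Ib}|\ge c$.
\end{itemize}
\end{proposition}

\begin{pf}
For $n=0$ this is \eqref{start}. Suppose that $z_{k-1}$ is constructed. By (a), $\|z_{k-1}\|_*\le\sum e^{-\s_0\sqrt{N_i}/2}=o(1)$.

Let $\s=\s_0(2N_{k-1})^{-1/2}$. On $Z_{k-1}$ we have $\|\cdot\|_\s\le\|\cdot\|_*$. So every $z\in Z_{k-1}$ within $r_kP_k^C$ of $z_{k-1}$ satisfies $\|z\|_\s\le\rho_0$. Consider, at such a point, a derivative of $J|_{Z_k}$ of order at most $5$ which is of odd order in the directions of $\cS_k$. In Lemma \ref{mom} it has $\lambda\ge N_k/2$. By Lemma \ref{arith}(i),
\be\label{odd}
\text{every such derivative is at most }Ce^{-\s N_k/2}\le r_k^{100}.
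\ee

\emph{Case 1: $k$ is not resonant.} By \eqref{odd} the Hessian on $Y_k$ is block diagonal up to a negligible error. So its inverse has norm at most $2\max(P_{k-1},1/\delta_5(N_k))\le P_k$. The gradient in the new directions is also controlled by \eqref{odd}. By the implicit function theorem, the old and new functions $S$ differ by at most $r_k^{90}$ on the polydisc of radius $2r_k$.

If $j$ does not exist, this gives $z_k$. If it does, (c) shows that the new $S_a$ takes values of both signs, of modulus at least $r_k^4/2$, within $r_k$ of $a_{k-1}$. Between these points there is a component of $\{|S_a|\le r_{k+1}^4\}$ with opposite values at its ends. By (d) and \eqref{pyartli} its length is less than $r_{k+1}$. Choose a zero $a_k$ in it, or any zero between the two points if $\cS_k$ is the last cluster. This gives (a)--(c).

By Cauchy's estimates, the $5$-jet of $S$ at the chosen point changes by at most $r_k^{1/2}$. These changes are summable and negligible compared with any fixed power of $1/P_j$. So (d) persists with the same exponent.

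\emph{Case 2: $k$ is resonant.} We first claim that the Hessian of $J|_{Z_{k-1}}$ at $z_{k-1}$ has an inverse of norm at most $2/\delta_2(N_k)$, and that the twist numbers of $(z_{k-1},e_k)$ have modulus at least $\delta_3(N_k)/2$.

If $\cS_k$ is wide, this follows from (H2), Lemma \ref{wkb} and \eqref{ideal}. If it is not, consider the clusters with $\bar k<i<k$. They have $N_i>\log^{20}N_k$, so $\|z_{k-1}-z_{\bar k}\|\le\delta_9(N_k)$. By Lemma \ref{mom} and \eqref{diag}, the entries of the Hessian of $\cK$ that link such a cluster to other clusters, or to $b,I,E$, are at most $\delta_9(N_k)$. By \eqref{far} its own block has an inverse of norm at most $2/\delta_{5/4}(N_k)$. So the claim follows from (H3).

Now $j=k$. The claim, Lemma \ref{gap} and \eqref{odd} give (b), and define $S$ near $(0,b,0)$. By \eqref{odd} and $|\mu_k|<\delta_5(N_k)$, up to errors $\delta_4(N_k)$ the $5$-jet of $S$ there is that of a function $s(b,I,E)$ of $E=a^2$, with $s_E=0$ at the base point. The component of the eliminated variable in the span of $\cS_k$ is $O(|a|(a^2+|\delta b|+|I|))$, where $\delta b$ is the increment of $b$. So it affects $s$ only at third order. Hence the second derivatives of $s$ are those that define the twist numbers.

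Use $\varpi=s_E$ and $E$ as coordinates in place of $b$ and $E$. Then
$$
S_a=2a\varpi,\qquad S_{aa}=2\varpi+4Es_{EE},\qquad S_{aI}=2as_{EI},\qquad S_{ab}=2as_{Eb} .
$$
The four functions \eqref{list} have differentials $A_1\,d\varpi+A_2\,dE$ at the base point, where $(A_1,A_2)$ is respectively
$$
(2,\,4s_{EE}),\qquad\Big(\frac{s_{Ib}}{s_{Eb}},\,-\frac{\Delta_*}{s_{Eb}}\Big),\qquad(2s_{II},\,4\Delta),\qquad(2s_{Ib},\,4\Delta_*).
$$
Along the level curve of $\Psi$ we have $\varpi=-(A_2/A_1)a^2+O(a^4)$. Therefore
$$
\Psi_b=A_1s_{Eb},\qquad X_\Psi^3S_a=-12A_2/A_1,\qquad S_{aaaa}=12s_{EE}.
$$
The twist numbers lie between $P_k^{-C}$ and $P_k^C$ in modulus. So (d) holds at $a=0$, and hence for $|a|\le r_k$.

Finally, for $|a|\le r_k$, \eqref{odd} gives
$$
S_a=\mu a+2s_{EE}a^3+O(P_k^Cr_k^5)
$$
with a real $\mu$. For at least one of $r=r_k$, $r=r_k/2$ we have $|\mu+2s_{EE}r^2|\ge\frac34|s_{EE}|r_k^2$. So $S_a(\pm r)$ have opposite signs and modulus at least $r_k^4$. We choose $a_k$ as in Case 1.
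\end{pf}

If the construction never stops, then $z_n$ converges in $\|\cdot\|_*$ to a critical point of $J$ of norm $o(1)$. Lemma \ref{reg} gives the solution required in Proposition \ref{P1}. It remains to cover the parameters at which the construction stops.

\section{The exceptional set}

\subsection{Counting the approximate solutions}

A \emph{state} is a triple $(\e,b,z_n)$ produced by the construction, and its \emph{size} is $P_n$. The construction involves choices, so we first bound the number of essentially different states.

\begin{lemma}\label{count}
There is $C_1$ such that, for $\delta\le P^{-C_1}$, the states of size at most $P$ can be split into at most $\delta^{-C}$ classes. In each class $n$ and $\cS_1,\dots,\cS_n$ are fixed, and $(\e,b,z_n)$ varies by at most $\delta$.
\end{lemma}

\begin{pf}
Let $\mathcal N(P,\delta)$ be the least number of classes. The states with $n=0$ are counted by a grid in $(\e,b)$. The others have $N_n\le P$ and $|\e|\ge1/P$.

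Take a class at resolution $P^{-C_1}$. Subdivide it by fixing $\e$ to precision $\delta^{10}$, and the singular modes up to $\Lambda=\delta^{-2}$. By Lemma \ref{move} with $\s=\s_0/N_n$, the functionals $J|_{Z_n}$ in a subclass agree up to $\delta^6$ on a fixed ball. Choose one of its states. If $C_1$ is large, (b) shows that all the others lie within $\delta^4$ of its graph $z=z(a,b)$, obtained by eliminating $Y_n$. Fixing $a$ and $b$ to precision $\delta^3$, we get
$$
\mathcal N(P,\delta)\le\delta^{-C}\mathcal N(P,P^{-C_1}).
$$

For $n\ge1$, (a) gives $\|z_n-z_{\bar n}\|\le\delta_9(N_n)$. Moreover $P_{\bar n}\le P_n^{1/2}$, by \eqref{far} if $n$ is resonant and directly otherwise. So a state of size between $\sqrt P$ and $P$ lies within $P^{-2C_1}$ of a state of size at most $\sqrt P$. There are at most $P^4$ possibilities for its list of clusters. Hence
$$
\mathcal N(P,P^{-C_1})\le P^C\big(1+\mathcal N(\sqrt P,P^{-2C_1})\big)\le P^{C'}\big(1+\mathcal N(\sqrt P,P^{-C_1/2})\big).
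$$
There are no states of size less than $\log(1/\e_0)$. Iterating, we obtain $\mathcal N(P,P^{-C_1})\le P^C$.
\end{pf}

\subsection{A local model}

Fix a state of level $n$ and size $P$, and a mode $\g\in\cS_k$, $k>n$, with $P=N^{o(1)}$, where $N=N_k$. Take $\Lambda=10N$ in the definition of $\tilde J$, and use $\theta=\vartheta(l^2-d_\g)$ in place of $\vartheta$. Form $\cK$ from $\tilde J$ and $e_\g$, and eliminate $Y_n$. This gives an analytic function $\tilde S(a,b,I,E,\theta)$ on a polydisc of radius $P^{-C}$.

Apply Lemmas \ref{move} and \ref{single} with $\s=(\log P)/N_n$, or with $\s=\s_0$ if $n=0$. This is legitimate because all $z\in Z_n$ within $P^{-3}$ of $z_n$ have $\|z\|_\s\le\rho_0$. For any fixed $A$ the resulting errors are smaller than $P^{-A}$, if $\e_0$ is small. Thus
\be\label{model}
\tilde S=S^0(a,b,I+E)-\frac h{32}(\kappa I^2+E^2)-\frac E2(d_\g+\theta)+O(P^{-A}),
\ee
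in the sense of derivatives of order at most $2$ in $(I,E)$ at $I=E=0$, uniformly in $(a,b,\theta)$. Here $S^0$ is $S$ with $\kappa=0$.

Consider another state that is within $N^{-C}$ of the given one and has the same singular modes up to $10N$. Use the second part of Lemma \ref{move} and Cauchy's estimates, noting that $\|e_\g\|_\s\le2e^{1.06\s N}$. They show that the derivatives of its reduced action, of order at most $4$ in $e_\g$, agree with those of $\tilde J$ up to $e^{-\s N}\le\delta_9(N)$. So that state determines a real point $(a,b,\theta)$ near the centre at which $\tilde S_a$ is negligible. There $\tilde S$ computes its Schur complements up to negligible errors.

\begin{lemma}\label{three}
Suppose that the given state has a resonant index, and let $\Psi$ be one of the functions \eqref{list}. Let $\tilde\Phi,\tilde\Psi,\tilde\mu$ be analytic functions of $(a,b,\theta)$ on the above polydisc, real for real arguments. Assume that, up to additive constants, they are within $P^{-A}$ of $S_a$, $\Psi$, $2S_I-\theta$, where $A$ is a large constant. Then the real points within $P^{-A}$ of the centre at which $|\tilde\Phi|,|\tilde\Psi|,|\tilde\mu|\le\delta$ are covered by three sets of diameter $P^C\delta^{1/3}$.

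The same holds if $\theta$ and $\tilde\mu$ are omitted. If there is no resonant index, it holds for $\Psi=S_I$ with $a$ and $\tilde\Phi$ omitted.
\end{lemma}

\begin{pf}
By (d) and Cauchy's estimates, $(a,\tilde\Psi,\tilde\mu)$ are coordinates on a box of size $P^{-C}$, and the change of coordinates is $P^C$-bi-Lipschitz. In these coordinates $\partial_a^3\tilde\Phi$ is close to $X_\Psi^3S_a$, so its modulus is at least $P^{-C}$. Take the line parallel to the $a$-axis through one point of the set. Every point of the set is within $P^C\delta$ of a point of this line at which $|\tilde\Phi|\le P^C\delta$. Apply \eqref{pyartli}. The other two cases are simpler.
\end{pf}

\subsection{Conclusion of the proof}

We classify the parameters by the first condition that fails, in the order (H1), (H2), (H3) at each step.

\medskip
\noindent{\bf Failure of (H3).} Let $N=N_k$ and $n=\bar k$. By \eqref{far}, $P_n=N^{o(1)}$. If there is no earlier resonant index, (H3) follows from (b), (d), \eqref{diag}, \eqref{model} and \eqref{ideal}. So we may assume that there is one.

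If the bound on the inverse holds, the twist numbers are Lipschitz in $\kappa$ with constant $\delta_2(N)^{-C}$. Therefore one of the following occurs:
\begin{itemize}
\item the bound on the inverse fails, and we put $\delta=\delta_2(N)$;
\item a twist number with $\kappa=0$ has modulus less than $\delta=\delta_{5/2}(N)$;
\item a twist number has modulus less than $\delta=\delta_3(N)$, for one of the at most $\delta_{5/2}(N)^{-2}$ values $\kappa\ge\delta_{5/2}(N)^2$.
\end{itemize}

Fix the alternative, the twist number and $\kappa$. By Lemma \ref{count}, the corresponding states of level $n$ split into $N^C$ classes of diameter $N^{-C}$, in which the mode $\g$ of \eqref{diag} and the singular modes up to $10N$ are fixed. Build the local model at one state of a class.

In the first alternative let $\tilde\Psi=\tilde S_{aa}$. In the other two let $\tilde\Psi$ be $\tilde S_{aa}$ times the twist number. This product is a minor of the Hessian of $\tilde S$ in $(a,b,I,E)$, bordered by the row and column of $a$. So it is analytic even where $\tilde S_{aa}=0$. By \eqref{model} and \eqref{ideal}, after division by $-h(1+\kappa)/16$ or $-h/16$ in the cases of $\Delta$ and $\Delta_*$, it is close to one of the functions \eqref{list}.

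At every state of the class, $|\tilde S_a|$, $|2\tilde S_E|$ and $|\tilde\Psi|$ are at most $N^C\delta$. In the first alternative this follows from (b) and the Schur complement formula. By Lemma \ref{three}, the parameters of the class lie in three sets of diameter $N^C\delta^{1/3}$.

\medskip
\noindent{\bf Failure of (H2).} Fix the vector $\g_k=(l_0,j_0)$, and let $q=q_k$, $n=k-1$. Then $P_n\le P:=1/\delta_6(q)$. By (b) and (d) there must be an earlier resonant index. Since the cluster is wide,
$$
|\om-j_0/l_0|\le C/N_k\le C\exp(-q^{1/20}).
$$
Split the states into $P^C$ classes of diameter $P^{-C}$, with the same singular modes up to $q^2$. In a class, Lemma \ref{move} with $\s=\s_0/q$ and $\Lambda=q^2$ shows that the functionals $J|_{Z_n}$ agree up to $\exp(-q^{1/21})$. The values of $\e$ agree to the same precision.

Argue as for (H3), with the thresholds $\delta_8(q),\delta_9(q),\delta_{10}(q)$ in place of $\delta_2(N),\delta_{5/2}(N),\delta_3(N)$. Now $\tilde\Psi$ is itself one of the functions \eqref{list}, and Lemma \ref{three} is used without $\theta$. For each class, alternative and value of $\kappa$ we get three sets of diameter $P^C\delta^{1/3}$.

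\medskip
\noindent{\bf Failure of (H1).} Let $N=N_k$, and suppose that $|\mu_i|,|\mu_k|<\delta:=\delta_{5/4}(N)$ with $\log N\le\log^4N_i$. Since step $i$ was performed, \eqref{far} gives $P_n=N_i^{o(1)}$ for $n=\bar\imath$. The points $z_{i-1}$ and $z_{k-1}$ are within $\delta_9(N_i)\le\delta_2(N)$ of $z_n$. The cluster $\cS_k$ is not wide, because $q_k\ge N_i$.

Split the states of level $n$ into $N^C$ classes of diameter $N^{-C}$, in which $i$, the modes in \eqref{diag}, and the singular modes up to $10N$ are fixed. Build the local model for the mode $\g\in\cS_k$, and put $\tilde\mu_k=2\tilde S_E$.

Suppose that $\cS_i$ is not wide. Define $\tilde\mu_i$ in the same way from its mode $\g'$, with the same $\tilde J$. As in \eqref{model}, up to $O(P_n^{-A})$,
$$
\tilde\mu_k=2S_I-d_\g-\theta,\qquad\tilde\mu_i=2S_I-d_{\g'}-\varkappa\,\theta,
$$
where $\varkappa=(l'^2-d_{\g'})/(l^2-d_\g)\in(0,\frac12)$. Apply Lemma \ref{three} with $\tilde\mu=\tilde\mu_k$ and $\tilde\Psi=(\tilde\mu_i-\varkappa\tilde\mu_k)/(2-2\varkappa)$. We get three sets of diameter $N^C\delta^{1/3}$ for each class.

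Suppose that $\cS_i$ is wide. Then $n=i-1$ and (H2) holds at step $i$. So we can solve for all of $Z_n$ in terms of $(b,\theta)$. By Lemma \ref{gap}, the small eigenvalue $\tilde\mu_i$ of the block of $\tilde J$ on $\cS_i$ is analytic in $(b,\theta)$ on a polydisc of radius $N_i^{-C}$. At its centre, Lemma \ref{wkb} and (H2) give
$$
|\partial_b\tilde\mu_i|\ge\delta_{10}(q_i)=N_i^{-o(1)}.
$$
The derivative of $\tilde\mu_i$ in $\vartheta$ is $O(N_i^2)$. Indeed its only large term is $-\sum(l^2-d_{\g''})\psi_{\g''}^2$, the sum over the modes $\g''$ of $\psi$, and $\psi$ is concentrated near $\cS_i$. Since $N\ge N_iK_i$ by Lemma \ref{arith}(i), we get $|\partial_\theta\tilde\mu_i|\le CK_i^{-2}\le N_i^{-1}$.

By \eqref{model}, Lemma \ref{move} and (H2), $\partial_\theta\tilde\mu_k=-1+o(1)$ and $|\partial_b\tilde\mu_k|\le N_i^{o(1)}$. So $(\tilde\mu_i,\tilde\mu_k)$ are $N^C$-bi-Lipschitz coordinates on a polydisc of radius $N^{-C}$. The parameters of each class lie in one set of diameter $N^C\delta$.

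\medskip
In all cases, for each integer $N$ (or $q$) we have obtained finitely many families of sets on which $|\e|\ge c/N$. Each family consists of $n_N$ sets of diameter at most $\rho_N$, with
$$
\log n_N+\log N=o(\log(1/\rho_N)).
$$
This gives \eqref{sum} and proves Proposition \ref{P1}.

\medskip
We append the facts about $\vb$ that were used in Section 2.

\begin{lemma}\label{base}
The equation $\ddot\eta+3\la\eta^2\ra\eta+\eta^3=0$ has an odd analytic solution of minimal period $2\pi$ with only odd harmonics. The function $\vb$ is a nondegenerate critical point of the action restricted to the kernel modes, for $\e=b=I=0$. The critical value $s(b,I)$ that continues it satisfies, at the origin, $s^\kappa_{II}<0$ for $0\le\kappa\le1$, and $s_{Ib}\ne0$ for $\nu=1$ and $\nu=5$.
\end{lemma}

\begin{pf}
The Fourier series of the Jacobi function $\mathrm{cn}$ (\cite{DLMF}, \S22.11) gives the solutions
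$$
\eta=4\sqrt2\sum_{k\ \mathrm{odd}}(-1)^{\frac{k-1}2}\frac{\mathfrak q^{k/2}}{1+\mathfrak q^k}\sin kt
$$
of $\ddot\eta+\alpha\eta+\eta^3=0$. Here $\mathfrak q$ is the nome and, with $n_k:=\la\eta^k\ra$,
$$
\alpha=\theta_4^4-\theta_2^4=1-24\sum_{k\ \mathrm{odd}}\frac{k\mathfrak q^k}{1+\mathfrak q^k},\qquad
n_2=16\sum_{k\ \mathrm{odd}}\frac{\mathfrak q^k}{(1+\mathfrak q^k)^2}.
$$
The function $\alpha-3n_2$ changes sign on $(0,1/50)$, and we take $\mathfrak q$ at its zero. On this interval $14\le dn_2/d\mathfrak q\le17$ and $23\le-d\alpha/d\mathfrak q\le25$. So $\varsigma:=-dn_2/d\alpha$ lies in $(\frac12,1)$.

The operator $L=\partial_t^2+\alpha+3\eta^2$ is invertible on odd periodic functions, because the period of this oscillator decreases strictly with the energy (\cite{BaB}, Lemmas 3 and 4). We have $\partial_\alpha\eta=-L^{-1}\eta$ and $L\eta=2\eta^3$. Hence
$$
\varsigma=2\la\eta L^{-1}\eta\ra,\qquad dn_4/d\alpha=-2n_2 .
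$$
The linearized equation is $Lw+6\la\eta w\ra\eta=0$. It implies $(1+3\varsigma)\la\eta w\ra=0$, so $w=0$. This is the nondegeneracy.

For $b=0$ we have $G_I'=u^3+3Iu$. So $\alpha=3n_2+3I$ and $d\alpha/dI=3/(1+3\varsigma)$. From $s_I=3n_2+\frac38(4-\kappa)I$ we get
$$
s^\kappa_{II}=-\frac{9\varsigma}{1+3\varsigma}+\frac{3(4-\kappa)}8<-\frac95+\frac32<0 .
$$
If $\nu=1$, then $s_b=n_2+I/2$ and $s_{Ib}=\frac12-3\varsigma/(1+3\varsigma)<0$.

If $\nu=5$, then $s_b=\frac16\la u^6\ra+\frac52I\la u^4\ra+O(I^2)$, where
$$
\la u^4\ra=2n_4+6n_2^2,\qquad\la u^6\ra=2n_6+30n_2n_4 .
$$
Multiplying the equation by $\eta$ and by $\eta^3$, and using conservation of energy, we find
$$
\tfrac52n_6=6\alpha n_2^2+\tfrac92n_2n_4-4\alpha n_4 .
$$
Differentiate in $\alpha$, and then put $\alpha=3n_2$ and $\varrho=n_4/n_2^2$. The result is
$$
\frac{10(1+3\varsigma)}{n_2^2}\,s_{Ib}=(34-18\varsigma)\varrho+306\,\varsigma-66>0 .
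$$
\end{pf}

\end{document}
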